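\documentclass[12pt]{article}

\usepackage{amstext}
\usepackage{latexsym}
\usepackage{amssymb}
\usepackage{amsmath}

\def\R{\mathbb R}
\def\HH{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\prf}{\noindent{\bf Proof\,:} }
\newcommand{\prfe}{{\hfill$\Box$}\bigskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Existence of toroidal geons for the Einstein-Vlasov system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
In 1955 Wheeler \cite{Wh} proposed that a ring of radiation can be held together by its own
gravity. We prove that such toroidal geons exist, as smooth, stationary and asymptotically flat
solutions of the massless Einstein-Vlasov system. So far the only known geons for this system
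were spherically symmetric. The mass and the angular momentum can be prescribed arbitrarily,
and static solutions as well as solutions with ergoregions occur. In contrast to the spherical
case, the ratio of the mass $M$ to the radius $R$ can be arbitrarily small. We also show that the
geons with angular momentum $|J|>MR/\sqrt{12}$ minimize the ADM mass locally, to leading order
in $M/R$, among axisymmetric maximal data with the same conserved quantities. The corresponding
coercivity estimate gives a conditional non-linear stability result, although these
equilibria have no rest mass and hence negative binding energy.
\end{abstract}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Introduction}

The Einstein-Vlasov system couples Einstein's equations to a gas of particles that move along
geodesics without colliding. For positive rest mass it describes star clusters and galaxies, and
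for rest mass zero it describes radiation in the limit of geometric optics. Two basic questions are
which steady states the system has, and which of them are selected by a variational principle.
The second question is asked because in the Newtonian case minimizers are stable \cite{GR}.

For massive particles in spherical symmetry, Wolansky \cite{Wol} suggested minimizing a particle
number-Casimir functional. Andr\'easson and Kunze \cite{AK} turned this into an obstacle problem and
obtained a minimizer from the positivity of the Casimir-binding energy. Recently Andr\'easson and
Martinson \cite{AM} corrected the range of exponents for which this positivity holds, and they
proved that minimizers of small compactness are static solutions. Such equilibria are bound because
their mass is less than the rest mass of their particles. Beyond spherical symmetry, the solutions
in \cite{AKR1,AKR2} are perturbations of spherical Newtonian steady states, and those in \cite{Jab}
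consist of massive particles on bound orbits around a Kerr black hole.

None of these approaches applies to radiation, which has neither a rest mass nor a Newtonian limit.
Wheeler \cite{Wh} called a self-gravitating body of radiation a geon. His basic example was a ring,
in which two beams of light circulate in opposite directions. Since the equations for the ring were
too difficult, he studied a spherically symmetric substitute instead; see also \cite{Er} for the
straight beams that approximate a thin ring. Spherically symmetric geons for the massless
Einstein-Vlasov system were constructed by Andr\'easson, Fajman and Thaller \cite{AFT}. A spherical
geon has to lie inside its photon sphere, so that $2M/R\ge 2/3$, and those that have been evolved
numerically are unstable \cite{AC}. For massive particles, highly relativistic tori have been found
numerically \cite{AAL1,AAL2}. The existence of axisymmetric steady states for massless particles
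has remained open, cf.~\cite{AA,Lam}.

The main purpose of this work is to solve this problem. We use metrics of the form
\begin{equation}\label{metric}
   g=-e^{2\nu}dt^2+e^{2\xi-2\nu}(d\rho^2+dz^2)+w^2e^{-2\nu}(d\varphi-\omega\,dt)^2,
   \qquad w=\rho B,
\end{equation}
where $\nu,\omega,B,\xi$ are functions of $x=(\rho,z)$ in the half-plane $\HH=\{\rho>0\}$. The
components of the momentum in the orthonormal frame along $\partial_\rho,\partial_z,\partial_\varphi$
are denoted by $p=(p_1,p_2,p_3)$. If $m$ is the rest mass and $p^0=\sqrt{m^2+|p|^2}$, then
\begin{equation}\label{EL}
   L=we^{-\nu}p_3\quad\mbox{and}\quad E=e^\nu p^0+\omega L
\end{equation}
are constant along geodesics. Thus a distribution function $f$ that is locally a function of $E$ and
$L$ solves the Vlasov equation. Its energy-momentum tensor has the frame components
$T^{\alpha\beta}=\int p^\alpha p^\beta f\,dp/p^0$.

\begin{definition}
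A toroidal geon is a solution $(g,f)$ of the Einstein-Vlasov system with $m=0$ such that $g$ is of the
form (\ref{metric}), smooth on $\R\times\R^3$ and asymptotically flat, and such that $f\ge 0$ is
smooth, stationary, axisymmetric and compactly supported in $\R^3\times(\R^3\setminus\{0\})$,
with a solid torus as its spatial support.
\end{definition}

The mechanism behind our solutions is as follows. Two opposite beams of light attract each other
\cite{TEP}, and so they can confine each other to a tube of radius $b$. Bend the tube into a circle
of radius one, and let its mass be of order $\eps$. Then the centrifugal force on a photon is of order
one, whereas the gravitational force towards the axis is of order $\eps\log(1/b)$. A balance is
therefore possible for $b\approx e^{-1/\eps}$. The field is weak at any fixed distance from the
ring, but it is of order one on the ring, and the full non-linearity of Einstein's equations acts on
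the scales in between. Thin rings are a classical device in fluid mechanics, and the separation of the
cross-section from the radial balance follows the pattern of Fraenkel's vortex rings \cite{Fr}.

We then return to the variational question. For a static geon the balance is a maximum of the leading
order energy as a function of the radius. Rotation changes this, since the energy stored in the
dragging of frames grows when the ring contracts. We prove that a geon which rotates fast enough lies
at the bottom of a well of the ADM mass. As in \cite{AK} this statement involves an obstacle. It holds
to leading order in $\eps$, and it does not give unconditional stability; we comment on this after
Theorem \ref{wellthm}.

The main results are stated in Section \ref{main_sect}. Section \ref{red_sect} contains the field
equations and the ansatz, and Section \ref{lim_sect} the two limit problems for $\eps\to 0$.
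A solution of a modified system is obtained in Section \ref{fix_sect}, and in Section \ref{geon_sect}
it is shown to be a geon. The coercivity estimate is proved in Section \ref{min_sect}.
Two technical lemmas are deferred to Section \ref{tech_sect}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Main results and ideas of proofs}
\label{main_sect}

The system is invariant under homotheties, so we may put the ring at $x_0=(1,0)$. We write
\[ d=|x-x_0|,\qquad b=e^{-1/\eps},\qquad c=\frac{e^{2\nu}}{w}. \]
Light that moves in the $\varphi$-direction has one of the angular velocities $\omega\pm c$.
The rotation of the geon is measured by a parameter $v\in\,]-1,1[$, and we put
\begin{equation}\label{params}
   j=\frac{v}{1+v^2},\quad\gamma=\frac{1+v^2}{1-v^2},\quad\vartheta=ve^{-2\gamma},\quad
   h_\pm(u,v)=\frac{e^{2u}\pm v}{1\pm ve^{2u}}\quad(u\le 0),
\end{equation}
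as well as
\[ A_\pm=A_0(1\pm\vartheta)^2,\qquad A_0=\frac{\pi\gamma e^{2\gamma}}{4(1-v^2)}. \]
Let $M$ be the ADM mass, let $dV$ be the volume element of a slice, and let
\[ J_\pm=\int\int\max\{\pm L,0\}\,f\,dp\,dV, \]
so that $J=J_+-J_-$ is the total angular momentum.

\begin{theorem}\label{mainthm}
Let $v\in\,]-1,1[$ and $\kappa\in\R$. For every sufficiently small $\eps>0$ there is a toroidal geon
with the following properties, where limits refer to $\eps\to 0$.
\begin{itemize}
\item[(a)] The matter is supported in $\{d\le 2b\}$. We have $f\le Cb^{-2}$, and $|L|\le C$ on the
support of $f$, with $C$ independent of $\eps$.
\item[(b)] $J=jM+\kappa M^2$, $M/\eps\to\pi\gamma^2$ and $J_\pm/\eps\to A_\pm$.
\item[(c)] $c\pm\omega\to h_\pm(-\gamma,v)$ uniformly on the support of the matter. Away from $x_0$
the functions $\nu,\omega,B-1,\xi$ tend to zero locally uniformly.
\end{itemize}
If $v=\kappa=0$, then the geon is static.
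\end{theorem}

\begin{cor}\label{maincor}
(a) For all $M>0$ and $J\in\R$ there are toroidal geons of mass $M$ and angular momentum $J$,
with arbitrarily large radius.

\noindent
(b) For the static geons the lapse $e^\nu$ on the ring tends to $1/e$.

\noindent
(c) If $|v|>e^{-2\gamma}$ and $\eps$ is small, then the matter lies in an ergoregion.

\noindent
(d) For each $\eps$ there are also solutions with any sufficiently small rest mass $m>0$ which have
the properties (a)-(c) of Theorem \ref{mainthm}. Their total rest mass $M_0$ satisfies
$M_0/M\to 0$ as $m\to 0$.
\end{cor}

For the variational result we admit initial data that need not be stationary. We call
$(\R^3,\bar g,k,f)$ \emph{admissible}, if it is a smooth, axisymmetric and asymptotically flat
solution of the Einstein-Vlasov constraints with ${\rm tr}\,k=0$, for any rest mass $m\ge 0$, which
is given in Brill coordinates $(\rho,z,\varphi)$. These coordinates exist under the usual fall-off
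conditions and are recalled in Section \ref{min_sect}. The slices $t={\rm const.}$ of our geons are
admissible. For $\Omega\subset\HH$ let
\[ {\cal J}(\Omega)=\int_{x\in\Omega}\int|L|\,f\,dp\,dV. \]
The quantities that belong to the geon from Theorem \ref{mainthm} are denoted by $M^\eps$ and $J_\pm^\eps$.

\begin{theorem}\label{wellthm}
Let $j^2>1/12$. There are a closed disc $D$ centred at $x_0$ and constants $c_1,C_1>0$, depending only
on $v$, with the following property. Let $C_0,\eta>0$, and let $\eps$ be sufficiently small. Then for
all admissible data with $f\le C_0b^{-2}$, and with $|L|\le C_0$ on the support of $f$, there is a point
$x_1=(R,z_1)\in D$ such that
\begin{eqnarray}\label{well}
   M-M^\eps & \ge & c_1\Big(\eps(R-1)^2+{\cal J}(\{|x-x_1|>\eta\})\Big)
   \nonumber\\ & & -\,C_1\Big(|J_+-J_+^\eps|+|J_--J_-^\eps|+{\cal J}(\HH\setminus D)\Big)-\eta\eps.
\end{eqnarray}
\end{theorem}

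Thus, among data with the same $J_\pm$ and with matter in $D$, the geon minimizes the mass up to
a factor $1+o(1)$, and all almost minimizers concentrate on a single circle of radius one.
The quantities $M$ and $J_\pm$, and the bounds for $f$ and $L$, are preserved by the axisymmetric
evolution. Consider an axisymmetric perturbation of the geon that changes $M$ and $J_\pm$ by small
relative amounts. By (\ref{well}), on every admissible slice of its development on which only a small
fraction of the photons has left $D$, the ring has neither expanded nor contracted nor broken up.
We do not prove global existence, and we do not exclude a gradual evaporation. Moreover, for
$j^2>1/12$ there is an ergoregion, so that an instability without axial symmetry is to be
expected \cite{Fri}. Corollary \ref{maincor}(d) shows that wells of this kind also occur for massive
particles with binding energy $M_0-M$ close to $-M$.

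In the proof of Theorem \ref{mainthm} we normalize the metric at the ring rather than at infinity.
In the core $d\le 2b$ the limit problem is a planar elliptic system. In the neck $b\ll d\ll 1$ it is a
system of ordinary differential equations in $\log d$, and by our normalization this is an initial
value problem. The main difficulty is the radial balance. On the scale of the core it is a
solvability condition of exponentially small size, far below the error terms. We therefore add an
artificial force $\tau$, which removes this condition, and we impose Bonazzola's virial identity
\cite{Bon} instead, which can be checked at leading order. An exact conservation law then shows that
$\tau=0$, and that the remaining Einstein equations hold.

The proof of Theorem \ref{wellthm} starts from Brill's mass formula, as do the mass-angular momentum
inequalities for black holes \cite{Dain}. We test the momentum constraint with a function that is
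modelled on the neck of the geon. This reduces the problem to a logarithmic energy, which is treated
much as in the theory of concentrated vortices \cite{Tur}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The reduced system}
\label{red_sect}

Throughout, $\nabla$ and $\Delta$ are the flat operators in the $(\rho,z)$-plane, and
$\partial=\partial_\rho-i\partial_z$. Let $f=F(E,L)$. Then $T^{11}=T^{22}$, and $T^{03}$ is the only
off-diagonal component. After integration over the direction of $(p_1,p_2)$ we have
$dp/p^0=2\pi w^{-1}dE\,dL$. Hence $\Pi=16\pi we^{-2\nu}T^{11}$ is the function of $(\nu,\omega,w)$
given by
\begin{equation}\label{Pidef}
   \Pi=16\pi^2e^{-4\nu}\int\int_{E>\omega L}F(E,L)
   \Big((E-\omega L)^2-c^2L^2-m^2e^{2\nu}\Big)_+\,dE\,dL.
\end{equation}
Differentiation yields
\[ \Pi_\nu=-16\pi we^{-2\nu}(T^{00}+2T^{11}+T^{33}),\quad
   \Pi_\omega=-16\pi w^2e^{-4\nu}T^{03},\quad\Pi_w=16\pi e^{-2\nu}T^{33}. \]
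Therefore the Einstein equations for (\ref{metric}), see \cite{Bar,AKR2}, consist of
\begin{eqnarray}
   \nabla\cdot(w\nabla\nu) & = & \tfrac12\,w^3e^{-4\nu}|\nabla\omega|^2-\tfrac14\,e^{2\xi}\Pi_\nu,
   \label{e1}\\
   \nabla\cdot(w^3e^{-4\nu}\nabla\omega) & = & e^{2\xi}\Pi_\omega,\label{e2}\\
   \Delta w & = & e^{2\xi}\Pi,\label{e3}\\
   \Delta\xi & = & -|\nabla\nu|^2+\tfrac34\,w^2e^{-4\nu}|\nabla\omega|^2+\tfrac12\,e^{2\xi}\Pi_w,
   \label{e4}
\end{eqnarray}
together with the complex equation
\begin{equation}\label{Qdef}
   {\cal Q}:=\partial^2w-2\,\partial\xi\,\partial w+2w(\partial\nu)^2
   -\tfrac12\,w^3e^{-4\nu}(\partial\omega)^2=0.
\end{equation}

We next specify $F$, for $m=0$. Fix $\chi\in C_0^\infty(]1,2[)$ with $\chi\ge 0$ and $\int L^3\chi\,dL=1$.
Let $G_0\in C^\infty(\R)$ vanish on $]-\infty,0]$ and be positive on $]0,\infty[$, and let $G_{i+1}$ be the
primitive of $G_i$ that vanishes at zero. The radial solution of $\Delta\psi=-G_1(\psi)$ in $\R^2$
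with $\psi(0)=1$ is strictly decreasing. It has a zero $r_0$, beyond which it equals $-a^{-1}\log(r/r_0)$ for some
$a>0$. We replace $\psi(r)$ by $\psi_0(r)=a\psi(r_0r)$ and $G_1$ by $ar_0^2G_1(\cdot/a)$, and we adjust the
other $G_i$ accordingly. Then
\begin{equation}\label{psi0}
   \Delta\psi_0=-G_1(\psi_0),\quad\psi_0(0)=a,\quad\psi_0(y)=-\log|y|\;\;\mbox{for}\;\;|y|\ge 1,
   \quad\int G_1(\psi_0)\,dy=2\pi.
\end{equation}
For $q=(q_+,q_-)\in\,]0,\infty[^2$ we take the two beams
\begin{equation}\label{ansatz}
   F(E,L)=\frac{1}{64\pi^2b^2}\sum_\pm\frac{q_\mp}{q_\pm}\,\chi(\pm L)\,
   G_0\Big(a-\frac{E/|L|-1}{\eps q_\pm}\Big),
\end{equation}
and we put $f=F(E,L)$ for $d\le 2b$ and $f=0$ elsewhere. By (\ref{EL}) the possible values of $E/|L|$ for
$\pm L>0$ fill the interval $[c\pm\omega,\infty[$. Thus the two beams occupy the regions where
\begin{equation}\label{psidef}
   \psi_\pm=a-\frac{c\pm\omega-1}{\eps q_\pm}
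\end{equation}
is positive. If $\sigma$ denotes the argument of $G_0$ in (\ref{ansatz}), then the bracket in (\ref{Pidef})
equals $L^2\eps q_\pm(\psi_\pm-\sigma)(2c+\eps q_\pm(\psi_\pm-\sigma))$. It follows that
\begin{equation}\label{Piform}
   \Pi=\Pi^++\Pi^-,\qquad
   \Pi^\pm=\frac{\eps^2q_+q_-}{2b^2}\,e^{-4\nu}\Big(c\,G_2(\psi_\pm)+\eps q_\pm G_3(\psi_\pm)\Big).
\end{equation}

On the core we use the variable $y=(x-x_0)/b\in Q=\{|y|\le 2\}$. The \emph{modified system} consists of
(\ref{e1})-(\ref{e4}), with $\Pi$ replaced by $e^{\tau y_1}{\bf 1}_Q\Pi$ for an unknown $\tau\in\R$. Let
$\Delta_n=\Delta+(n-2)\rho^{-1}\partial_\rho$ be the Laplacian on axisymmetric functions in $\R^n$; for
$n=2$ these are the functions that are even in $\rho$. With
\[ Y=(\nu,\omega,B-1,\xi),\qquad(n_1,n_2,n_3,n_4)=(3,5,4,2), \]
the modified system reads $\Delta_{n_i}Y_i={\cal S}_i$, where
\begin{eqnarray*}
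   {\cal S}_1 & = & -B^{-1}\nabla B\cdot\nabla\nu+\tfrac12\,w^2e^{-4\nu}|\nabla\omega|^2
   -\tfrac14\,{\bf 1}_Qe^{\tau y_1+2\xi}w^{-1}\Pi_\nu,\\
   {\cal S}_2 & = & (4\nabla\nu-3B^{-1}\nabla B)\cdot\nabla\omega
   +{\bf 1}_Qe^{\tau y_1+2\xi+4\nu}w^{-3}\Pi_\omega,\\
   {\cal S}_3 & = & {\bf 1}_Qe^{\tau y_1+2\xi}\rho^{-1}\Pi,\\
   {\cal S}_4 & = & -|\nabla\nu|^2+\tfrac34\,w^2e^{-4\nu}|\nabla\omega|^2
   +\tfrac12\,{\bf 1}_Qe^{\tau y_1+2\xi}\Pi_w.
\end{eqnarray*}
We will solve it with $Y(x_0)=0$. Accordingly, ${\cal G}_nS$ denotes the solution of $\Delta_nu=S$ whose
gradient is the Newtonian field of $S$ in $\R^n$, and which vanishes at $x_0$. All functions are even in $z$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The limit problems}
\label{lim_sect}

For $Y=O(\eps)$ and bounded $\psi_\pm,\tau$, (\ref{psidef}) and (\ref{Piform}) show that the matter terms
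in ${\cal S}$ are equal to
\begin{equation}\label{core}
   S^{\rm core}=\frac{\eps}{b^2}\,{\bf 1}_Qe^{\tau y_1}\Big(q_+G_1(\psi_-)\,{\bf e}_++q_-G_1(\psi_+)\,{\bf e}_-\Big),
   \qquad{\bf e}_\pm=\Big(\frac14,\pm\frac12,0,\frac14\Big),
\end{equation}
up to an error $O(\eps^2/b^2)$. In particular, the source of $2\nu\pm\omega$ contains only $\psi_\mp$: each beam
is confined by the other one. Let
\[ {\cal N}S(y)=\frac{1}{2\pi}\int_Q\log\frac{|y-y'|}{|y'|}\,S(y')\,dy'. \]
Let ${\cal X}$ be the Banach space of triples $\Theta=(\psi_+,\psi_-,\tau)$, where $\psi_\pm\in C(Q)$ are
even in $y_2$ and $\tau\in\R$. The limit problem in the core is ${\cal T}(\Theta)=0$, for the $C^1$-map
\[ {\cal T}:{\cal X}\to{\cal X},\qquad{\cal T}(\Theta)=\Big(\big(\psi_\pm-a+{\cal N}[e^{\tau y_1}G_1(\psi_\mp)]\big)_\pm,\;
   \int_Qy_1(\psi_++\psi_-)\,dy\Big). \]
It does not depend on $q$, and it is solved by $\Theta_0=(\psi_0,\psi_0,0)$. The derivative
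${\cal A}=D{\cal T}(\Theta_0)$ is a compact perturbation of the identity, and it is invertible by Lemma
\ref{nondeg} ahead.

In the neck we use the variable $s=\eps\log(d/b)\in[0,1]$. For $Y=X(s)$ the leading terms of the system are
\begin{equation}\label{neck}
   X_1''=\tfrac12\,e^{-4X_1}(X_2')^2,\quad X_2''=4X_1'X_2',\quad X_3=0,\quad
   X_4''=-(X_1')^2+\tfrac34\,e^{-4X_1}(X_2')^2.
\end{equation}
In view of (\ref{psi0}) and (\ref{core}) we prescribe $X(0)=0$ and $X'(0)=q_+{\bf e}_++q_-{\bf e}_-$. The functions
$q_\pm(s)=2X_1'\pm e^{-2X_1}X_2'$ then satisfy
\begin{equation}\label{qode}
   q_\pm'=\tfrac12\,q_\pm(q_\pm-q_\mp),\qquad q_\pm(0)=q_\pm.
\end{equation}
Their product is constant, and $X_4''=X_1''-q_+q_-/4$. Writing $\bar q_\pm=q_\pm(1)$, we get
\begin{equation}\label{ends}
   X_1'(1)=\frac{\bar q_++\bar q_-}{4},\quad e^{-2X_1(1)}X_2'(1)=\frac{\bar q_+-\bar q_-}{2},\quad
   X_4'(1)=\frac{\bar q_++\bar q_--\bar q_+\bar q_-}{4}.
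\end{equation}
The virial identity and the condition on $J$ will turn into the equation ${\cal B}_0(q)=0$, where
\[ {\cal B}_0(q)=\Big(\frac{\bar q_++\bar q_--\bar q_+\bar q_-}{4},\;
   \frac{\pi}{8}\big((1-2j)\bar q_--(1+2j)\bar q_+\big)\Big). \]

\begin{lemma}\label{necklem}
Let $q_\pm^*=2\gamma(1\mp\vartheta)/(1\pm\vartheta)$. For $q$ near $q^*$ the solution $X$ exists on $[0,1]$.
We have ${\cal B}_0(q^*)=0$, and $D{\cal B}_0(q^*)$ is invertible. For $q=q^*$ it holds that $X_1'(1)=\gamma^2$ and
\begin{equation}\label{neckend}
   e^{-2X_1(1)}(1\mp X_2(1))=h_\pm(-\gamma,v),\qquad
   e^{-2X_1(1)}=\frac{(1-v^2)e^{-2\gamma}}{1-\vartheta^2}=:c_0.
\end{equation}
\end{lemma}
\prf Let $u=\gamma(s-1)$. Differentiation shows that
\[ q_\pm(s)=2\gamma\,\frac{1\mp ve^{2u}}{1\pm ve^{2u}} \]
solves (\ref{qode}) with $q=q^*$. Here $\bar q_\pm=2/(1\pm2j)$, which gives ${\cal B}_0(q^*)=0$ and
$X_1'(1)=1/(1-4j^2)=\gamma^2$. The map $q\mapsto\bar q$ is a local diffeomorphism. The second component of
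${\cal B}_0$ is linear in $\bar q$, and its kernel is the line through $\bar q$. The derivative of the first
component in the direction $\bar q$ is $-\bar q_+\bar q_-/4\ne 0$. Hence $D{\cal B}_0(q^*)$ is invertible.
Next, we have
\begin{equation}\label{hprime}
   \partial_uh_\pm=\frac{2(1-v^2)e^{2u}}{(1\pm ve^{2u})^2}=(h_++h_-)\,\frac{1\mp ve^{2u}}{1\pm ve^{2u}}.
\end{equation}
Therefore $(h_\pm(u,v))_\pm$ and $(e^{2X_1}\pm X_2)_\pm$ both solve the linear system
$\sigma_\pm'=\frac12\,q_\pm(s)(\sigma_++\sigma_-)$. Since $c_0=\frac12(h_++h_-)(-\gamma,v)$, this yields
\[ c_0(e^{2X_1}\pm X_2-1)=h_\pm(u,v)-h_\pm(-\gamma,v). \]
Now (\ref{neckend}) follows by taking $s=1$, where $h_\pm=1$. \prfe

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Solution of the modified system}
\label{fix_sect}

Let $W_n=(b+d)^{-2}(1+d)^{1-n}$. We introduce constants $\Lambda,K\ge 1$ and small numbers $\delta_0,\delta>0$.
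They will be chosen in this order, and $\eps$ is chosen last. We always assume that
$\bar\delta=\delta e^\Lambda+K\eps$ is small. In this section, $C$ and the $O$-symbols are independent of
$\Lambda,K,\delta_0,\delta$ and $\eps$. Let ${\cal K}$ be the set of all $(q,\Theta,Z)$ such that
\[ |q-q^*|\le\delta_0,\qquad\|\Theta-\Theta_0\|\le\delta, \]
and such that $Z:\HH\to\R^4$ is measurable, even in $z$, and satisfies
\begin{equation}\label{Zset}
   |Z_i|\le K\eps^2W_{n_i},\qquad\int_{d<r}|Z|\,dx\le\eps\delta e^{\Lambda s(r)}\quad\mbox{for}\quad r\in[b,\tfrac12].
\end{equation}
On the functions $Z$ we use the weak-$\ast$ topology of $L^\infty$, in which (\ref{Zset}) defines a compact,
convex and metrizable set.

To $(q,\Theta,Z)\in{\cal K}$ we associate
\[ S^0=S^{\rm core}+\frac{\eps^2}{d^2}\,X''(s)\,{\bf 1}_{\{b\le d\le 1/2\}},\qquad
   S=S^0+Z,\qquad Y_i={\cal G}_{n_i}S_i. \]
Next we form ${\cal S}$. For this the derivatives of $\Pi$ are computed from (\ref{psidef}) and (\ref{Piform}).
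Then the components $\psi_\pm$ of $\Theta$ are inserted as the arguments of $G_1,G_2,G_3$, and $Y$ is inserted
everywhere else. The right-hand side of (\ref{psidef}), evaluated for $Y$ and viewed as a function on $Q$,
is denoted by $\psi_\pm[Y]$. Lastly, let $\nu_\infty,\omega_\infty,B_\infty$ be the limits at infinity, and let
\begin{equation}\label{MJ}
   M=\frac12\int_\HH\rho\,S_1\,dx,\qquad J=-\frac18\,B_\infty e^{-2\nu_\infty}\int_\HH\rho^3S_2\,dx,
\end{equation}
\[ {\cal B}=\frac1\eps\Big(\frac{1}{2\pi}\int_\HH S_4\,dx,\;J-jM-\kappa M^2\Big). \]

\begin{lemma}\label{estlem}
For $(q,\Theta,Z)\in{\cal K}$ the following assertions hold:
\begin{itemize}
\item[(a)] $Y=O(\eps)$ for $d\le 2b$, and $(\nu_\infty,\omega_\infty,B_\infty)=(X_1(1),X_2(1),1)+O(\bar\delta)$;
\item[(b)] $|{\cal S}_i-S_i^0|\le C\eps^2W_{n_i}$;
\item[(c)] $\int_{d<r}|{\cal S}-S^0|\,dx\le C\eps\,(\Lambda^{-1}\delta e^{\Lambda s(r)}+K\eps)$ for $r\in[b,\frac12]$;
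\item[(d)] $\psi_\pm[Y]=a-{\cal N}[e^{\tau y_1}G_1(\psi_\mp)]+O(K\eps)$ in $C^1(Q)$;
\item[(e)] $M=\pi\eps\,(X_1'(1)+O(\bar\delta))$ and ${\cal B}={\cal B}_0(q)+O(\bar\delta)$.
\end{itemize}
\end{lemma}
\prf The functions $S_i$ satisfy the hypotheses of Lemma \ref{green} ahead, with a fixed $K_0$ and with
$CK$ in place of $K$. Thus
\begin{equation}\label{gradY}
   |\nabla Y_i|\le C\eps\,(b+d)^{-1}(1+d)^{2-n_i},
\end{equation}
and in particular $Y=O(\eps)$ on the core. For $2b\le r\le 1/2$ we get from (\ref{psi0}), (\ref{core}) and (\ref{Zset})
\begin{equation}\label{flux}
   \frac{1}{2\pi\eps}\int_{d<r}S\,dx=X'(0)+\int_0^{s(r)}X''\,ds+O(\delta e^{\Lambda s(r)})
   =X'(s(r))+O(\delta e^{\Lambda s(r)}).
\end{equation}
Hence (\ref{g2}) yields, for $2b\le d\le 1/2$,
\[ \Big|\frac d\eps\,\nabla Y-X'(s)\nabla d\Big|\le C\,{\cal R},\qquad
   {\cal R}=\delta e^{\Lambda s}+K\eps+\frac bd+\sqrt d. \]
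Radial integration gives $|Y-X(s)|\le C(\delta e^{\Lambda s}+K\eps)$ in the same region. Together with (\ref{gradY})
this proves (a). It also shows that $\nu$ is bounded and that $B=1+O(\bar\delta)$ on all of $\HH$.

By (\ref{gradY}) the quadratic terms in ${\cal S}_i$ are bounded by $C\eps^2W_{n_i}$. In fact, for large $d$ they
are $O(\eps^2d^{-5})$, $O(\eps^2d^{-6})$ and $O(\eps^2d^{-4})$ for $i=1,2,4$, respectively. The matter terms differ
from $S^{\rm core}$ by $O(\eps^2/b^2)$, and (b) follows. For $2b\le d\le 1/2$ we insert the above approximations
of $Y$ and $\nabla Y$, as well as $\rho=1+O(d)$, into the quadratic terms. By (\ref{neck}) we obtain
$|{\cal S}-S^0|\le C\eps^2d^{-2}{\cal R}$. Since $\eps\,d^{-2}dx=ds\,d\theta$ in polar coordinates, this
integrates to (c); the core contributes $O(\eps^2)$ by (b).

On the core we have $c\pm\omega-1=2\nu\pm\omega-(B-1)+O(\eps^2)$ in $C^1(Q)$. Also $|S-S^{\rm core}|\le CK\eps^2b^{-2}$
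there. Hence (\ref{g3}) and (\ref{core}) show that
\[ c\pm\omega-1=\eps q_\pm\,{\cal N}[e^{\tau y_1}G_1(\psi_\mp)]+O(K\eps^2), \]
which is (d). Finally, $\int_\HH|\rho^{n_i-2}-1|\,|S_i|\,dx$ and $\int_{d>1/2}|S|\,dx$ are $O(K\eps^2)$. Therefore
$\int_\HH\rho^{n_i-2}S_i\,dx=2\pi\eps\,(X_i'(1)+O(\bar\delta))$ by (\ref{flux}), and (e) is a consequence of (a) and
(\ref{ends}). \prfe

\begin{lemma}\label{fixlem}
For suitable $\Lambda$ and $K$, for arbitrarily small $\delta_0$ and $\delta$, and for all sufficiently small $\eps$,
there is $(q,\Theta,Z)\in{\cal K}$ such that $S={\cal S}$, $\psi_\pm=\psi_\pm[Y]$ and ${\cal B}=0$.
\end{lemma}
\prf We define a map $(q,\Theta,Z)\mapsto(\hat q,\hat\Theta,\hat Z)$ on ${\cal K}$ by
\begin{eqnarray*}
   \hat q & = & q-D{\cal B}_0(q^*)^{-1}{\cal B},\\
   \hat\Theta & = & \Theta-{\cal A}^{-1}\Big(\big(\psi_\pm-\psi_\pm[Y]\big)_\pm,\;\int_Qy_1(\psi_++\psi_-)\,dy\Big),\\
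   \hat Z & = & {\cal S}-S^0.
\end{eqnarray*}
With $C$ from Lemma \ref{estlem}, let $\Lambda=K=4C$. By (b) and (c) of this lemma, $\hat Z$ satisfies (\ref{Zset})
for small $\eps$, even with the right-hand sides halved. By (e) and Lemma \ref{necklem},
$|\hat q-q^*|\le o(\delta_0)+C\bar\delta$. By (d), $\hat\Theta=\Theta-{\cal A}^{-1}{\cal T}(\Theta)+O(K\eps)$, so that
$\|\hat\Theta-\Theta_0\|\le o(\delta)+CK\eps$. Taking first $\delta_0$, then $\delta$ and then $\eps$ small, we obtain
$|\hat q-q^*|\le\delta_0/2$ and $\|\hat\Theta-\Theta_0\|\le\delta/2$. Hence ${\cal K}$ is mapped into itself.

Now fix $\eps$. If a sequence converges in ${\cal K}$, then the corresponding $Y$ and $\nabla Y$ converge locally
uniformly, and by (\ref{gradY}) also $\nu_\infty$ and $B_\infty$ converge. Thus the map is continuous, by dominated
convergence. The operator $I-{\cal A}^{-1}$ is compact and the functions $\psi_\pm[Y]$ are bounded in $C^1(Q)$.
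Hence the image of ${\cal K}$ is relatively compact. The Schauder-Tychonoff theorem provides a fixed point,
which has the stated properties. \prfe

Since $\delta_0$ and $\delta$ can be taken arbitrarily small, we may let them tend to zero slowly with $\eps$.
Then $q\to q^*$, $\Theta\to\Theta_0$ and $\bar\delta\to 0$.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{The solution is a geon}
\label{geon_sect}

Let $Y$ be the solution of the modified system from Lemma \ref{fixlem}. By Lemma \ref{estlem}(d) the functions
$\psi_\pm$ are close to $\psi_0$ in $C^1(Q)$. Hence they are negative for $3/2\le|y|\le 2$, and the set
$\{\psi_+>0\}\cup\{\psi_->0\}$ is bounded by a radial graph near the unit circle. Thus the cut-off at
$|y|=2$ causes no singularity, and the spatial support of $f$ is a solid torus. On the support of $f$ we have
$1\le|L|\le 2$ and $E/|L|\le 1+a\eps q_\pm$, so that $|p|$ is bounded from above and from below. By elliptic
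regularity in $\R^{n_i}$, the components of $Y$ extend to smooth functions on $\R^2$ that are even in $\rho$.

The sources decay as noted in the proof of Lemma \ref{estlem}, and $\int S_4\,dx=0$. It follows that, as $|x|\to\infty$,
\begin{equation}\label{decay}
\begin{array}{ll}
   \nu-\nu_\infty=-M|x|^{-1}+O(|x|^{-3/2}),\qquad & \omega-\omega_\infty=O(|x|^{-3}),\\[1ex]
   B-B_\infty=O(|x|^{-2}), & \xi-\xi_\infty=O(|x|^{-3/2})
\end{array}
\end{equation}
for a constant $\xi_\infty$. By the Schauder estimates each derivative gains a factor $|x|^{-1}$.

\begin{lemma}\label{taulem}
We have $\tau=0$ and ${\cal Q}=0$. Moreover, $\xi-\log B$ is constant on the axis.
\end{lemma}
\prf For real functions $\lambda$ and $u$ one has
\[ \bar\partial\big(\lambda(\partial u)^2\big)=2\,\partial u\,\nabla\cdot(\lambda\nabla u)-\partial\lambda\,|\nabla u|^2. \]
We apply this to the last two terms of ${\cal Q}$, and we use (\ref{e1})-(\ref{e4}) with $\tilde\Pi=e^{\tau y_1}{\bf 1}_Q\Pi$
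in place of $\Pi$. The terms that contain $|\nabla\nu|^2$ or $|\nabla\omega|^2$ cancel, and there remains
\[ \bar\partial{\cal Q}=e^{2\xi}\Big(\partial\tilde\Pi-\tilde\Pi_\nu\,\partial\nu-\tilde\Pi_\omega\,\partial\omega
   -\tilde\Pi_w\,\partial w\Big)=\frac\tau b\,e^{2\xi}\,\tilde\Pi\quad\mbox{in}\;\;\HH. \]
The function ${\cal Q}$ is smooth on $\R^2$. Since $w$ is odd in $\rho$, we have
${\cal Q}(-\rho,z)=-\overline{{\cal Q}(\rho,z)}$, and so the real function $\bar\partial{\cal Q}$ is even in $\rho$.
Furthermore, ${\cal Q}=O(|x|^{-2})$ by (\ref{decay}); here the condition $\int S_4\,dx=0$ enters, through the term
$\partial\xi\,\partial w$. The divergence theorem now yields
\[ 0=\int_{\R^2}\bar\partial{\cal Q}\,dx=\frac{2\tau}{b}\int_\HH e^{2\xi}\,\tilde\Pi\,dx. \]
The last integral is positive, whence $\tau=0$. Therefore ${\cal Q}$ is an entire function of $\rho+iz$ that tends
to zero, i.e., ${\cal Q}=0$. On the axis this equation reads $-2iB_z+2iB\xi_z=0$. \prfe

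\noindent
{\bf Proof of Theorem \ref{mainthm}\,:} By Lemma \ref{taulem} all Einstein equations hold, and $f$ is a smooth
solution of the Vlasov equation. It remains to normalize the solution.

First we add a constant to $\xi$ so that $\xi=\log B$ on the axis, and we multiply $F$ by a constant so that
$e^{2\xi}F$ is unchanged. The equations are preserved, and both constants are bounded by (\ref{gradY}). Now the
metric is smooth across the axis, and $\xi_\infty=\log B_\infty$. Next let $\lambda=e^{\nu_\infty}/B_\infty$. We
replace $g$ by $\lambda^2g$ and $f(x,p)$ by $\lambda^{-2}f(x,p)$, which is again a solution, and we use the new
coordinates $\lambda e^{\nu_\infty}t$ and $\varphi-\omega_\infty t$. The metric keeps the form (\ref{metric}),
with the coefficients
\begin{equation}\label{renorm}
   \nu-\nu_\infty,\qquad B_\infty e^{-2\nu_\infty}(\omega-\omega_\infty),\qquad B/B_\infty,\qquad\xi-\xi_\infty.
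\end{equation}
By (\ref{decay}) it is asymptotically flat with ADM mass $M$, and we have obtained a toroidal geon which satisfies (a).

From the formula for $\Pi_\omega$ we see that, before the homothety,
\[ J_\pm=\mp\frac18\int_Qe^{2\xi}\Pi^\pm_\omega\,b^2dy=\frac\pi8\,\eps\,(q^*_\mp+o(1)). \]
The homothety multiplies $J_\pm$ by $\lambda^2=c_0^{-1}+o(1)$, and $\pi q^*_\mp/(8c_0)=A_\pm$. Integrating (\ref{e2})
and comparing the fluxes at infinity shows that $J_+-J_-$ is the number $J$ from (\ref{MJ}). Thus (b) follows from
${\cal B}=0$, Lemma \ref{estlem}(e) and Lemma \ref{necklem}. The first part of (c) follows from (\ref{renorm}),
Lemma \ref{estlem}(a) and (\ref{neckend}). The second part follows from (\ref{gradY}), and from $\xi=\log B$ on the axis.

If $v=\kappa=0$, then the map from the proof of Lemma \ref{fixlem} preserves the closed convex subset of ${\cal K}$ on
which $q_+=q_-$, $\psi_+=\psi_-$ and $Z_2=0$. A fixed point in this subset has $\omega=0$, and $f$ is even in $p$. \prfe

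\noindent
{\bf Proof of Corollary \ref{maincor}\,:} For (a) we take $v=0$ and $\kappa=J/M^2$, and we apply the homothety that gives
the prescribed mass. It preserves $J/M^2$, and the radius becomes $M/M^\eps$. For (b) we note that $h_\pm(-1,0)=e^{-2}$.
Next, $g_{tt}=-w^2e^{-2\nu}(c+\omega)(c-\omega)$, and $h_+h_-<0$ at $u=-\gamma$ if $|v|>e^{-2\gamma}$. This is (c).

For (d) we keep $F$, and we denote the function (\ref{Pidef}) for rest mass $m$ by $\Pi^{(m)}$. It is smooth, and for
fixed $\eps$ we have $\Pi^{(m)}\to\Pi$ in $C^1$ as $m\to 0$. We add to ${\cal S}$ the matter terms that belong to
$\Pi^{(m)}-\Pi$, evaluated at $Y$. The bounds for $\hat Z$ in the proof of Lemma \ref{fixlem} hold with room to spare,
so that there is still a fixed point if $m$ is small. Since $E/|L|$ increases with $m$, the matter is still confined to
$\{\psi_+>0\}\cup\{\psi_->0\}$. The rest of the argument is unchanged. Finally, $|L|$ is bounded from below on the
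support, whence $M_0\le Cm(J_++J_-)$. \prfe

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Rotating geons and the minimization of the mass}
\label{min_sect}

We recall the following facts from \cite{Br,Chr}. An axisymmetric, asymptotically flat metric on $\R^3$ with the
fall-off assumed in \cite{Chr} can be written as
\[ \bar g=e^{2\alpha-2U}(d\rho^2+dz^2)+\rho^2e^{-2U}(d\varphi+a_1\,d\rho+a_2\,dz)^2, \]
where $\alpha=0$ on the axis, and where $U$ and $\alpha$ decay at infinity. If ${\rm Sc}$ denotes the scalar curvature and
\[ \Sigma=|\nabla U|^2+\tfrac12\,e^{2\alpha-2U}\,{\rm Sc}+\tfrac14\,\rho^2e^{-2\alpha}(\partial_za_1-\partial_\rho a_2)^2, \]
then
\begin{equation}\label{brill}
   -\Delta\alpha=\Sigma-2\Delta_3U\qquad\mbox{and}\qquad M=\frac14\int_\HH\rho\,\Sigma\,dx.
\end{equation}
We have $dV=2\pi\rho\,e^{2\alpha-3U}dx$ and $L=\rho e^{-U}p_3$. For admissible data the Hamiltonian constraint gives
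${\rm Sc}\ge|k|^2+16\pi\int|p|f\,dp$.

\begin{lemma}\label{duallem}
For admissible data, and for every Lipschitz function $\omega$ with compact support in $\HH$,
\[ M\ge\frac14\int_\HH\rho\,\Big(|\nabla U|^2-\frac14\,\rho^2e^{-4U}|\nabla\omega|^2\Big)\,dx
   +\int\int(e^U|p|+\omega L)\,f\,dp\,dV. \]
\end{lemma}
\prf From (\ref{brill}) we obtain
\[ M\ge\frac14\int_\HH\rho\,|\nabla U|^2dx+\frac{1}{16\pi}\int e^U|k|^2\,dV+\int\int e^U|p|\,f\,dp\,dV. \]
Since $\partial_\varphi$ is a Killing field and ${\rm tr}\,k=0$, the momentum constraint yields
\[ 8\pi\,\Big|\int\int\omega Lf\,dp\,dV\Big|=\Big|\int k(\partial_\varphi,{\rm grad}\,\omega)\,dV\Big|
   \le\int\frac{|k|}{\sqrt2}\,\rho e^{-\alpha}|\nabla\omega|\,dV, \]
where we have used that ${\rm grad}\,\omega$ is orthogonal to $\partial_\varphi$ and has the length
$e^{U-\alpha}|\nabla\omega|$. The last integrand is at most $\frac12e^U|k|^2+\frac14\rho^2e^{-U-2\alpha}|\nabla\omega|^2$,
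and the claim follows. \prfe

Let $D'=\{d<1/2\}$, and let $D=\{d\le r_*\}$ for some $r_*\le 1/4$ that will be chosen below. In the next two lemmas we consider a
sequence $\eps\to 0$, and admissible data with
\begin{equation}\label{sequ}
   f\le C_0b^{-2},\qquad|L|\le C_0\;\;\mbox{on}\;\;{\rm supp}\,f,\qquad M+J_++J_-=O(\eps).
\end{equation}
We define densities $N_\pm$ with respect to $dx$ by
\[ N_\pm(x)=2\pi\,{\bf 1}_D\,e^{2\alpha-2U}\int_{e^U|p|\le1/\eps}\max\{\pm L,0\}\,f\,dp_1\,dp_2\,dL. \]
The particles with $e^U|p|>1/\eps$ contribute at most $C_0\eps M=O(\eps^2)$ to $J_\pm$. After passing to a subsequence,
$N_\pm/\eps$ converges weakly to a measure $\mu_\pm$ on $D$.

\begin{lemma}\label{Lrlem}
Let $1\le r<\infty$. For small $\eps$ we have
\[ \|U\|_{L^r(D')}\le C_r\sqrt\eps,\qquad\|e^{|U|}\|_{L^r(D')}\le C_r,\qquad\|N_\pm\|_{L^r}\le C_r\,\eps^{-2}b^{-2}. \]
\end{lemma}
\prf By (\ref{brill}) we have $\int\rho\,|\nabla U|^2dx\le\int\rho\,\Sigma\,dx=O(\eps)$. Sobolev's inequality in $\R^3$ gives
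$\|U\|_{H^1(D')}=O(\sqrt\eps)$, so that the first two bounds follow from the planar inequalities of Sobolev and Trudinger.
Let $G(x,x')=\frac{1}{4\pi}\log(1+4\rho\rho'|x-x'|^{-2})$ be the Green function of $\HH$. From (\ref{brill}) and an
integration by parts we get
\[ \alpha(x)=\int_\HH G\,\Sigma\,dx'+2\int_\HH\rho'\,\nabla'(G/\rho')\cdot\nabla U\,dx'. \]
For $x\in D$ and $x'\notin D'$ we have $G\le C\rho'$ and $|\nabla'(G/\rho')|\le C(1+|x'|)^{-3}$. Hence
\[ |\alpha(x)|\le C\sqrt\eps+C\int_{D'}\Big(\Sigma(x')\log\frac{1}{|x-x'|}+\frac{|\nabla U(x')|}{|x-x'|}\Big)\,dx',
   \quad x\in D. \]
Here $\|\Sigma\|_{L^1(D')}$ and $\|\nabla U\|_{L^2(D')}$ tend to zero. Thus $e^{|\alpha|}$ is bounded in every $L^r(D)$ for small
$\eps$, by Jensen's inequality as in \cite{BM} for the first term, and by Trudinger's inequality for the second. It remains to note
that $N_\pm\le C\eps^{-2}b^{-2}e^{2\alpha-4U}$. \prfe

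\begin{lemma}\label{liminf}
Let $u_0\le 0$ and $v_0\in\,]-1,1[$, and let $h_\pm^0$ and $h_\pm^1$ be the values of $h_\pm$ and $\partial_uh_\pm$ at
$(u_0,v_0)$. Put $\sigma=h_+^1\mu_++h_-^1\mu_-$. Then
\begin{eqnarray*}
   \liminf\frac M\eps & \ge & \sum_\pm(h_\pm^0-u_0h_\pm^1)\int_D\frac{d\mu_\pm}{\rho}
   -\frac{1}{2\pi}\sum_{x\in D}\frac{\sigma(\{x\})^2}{\rho^3}
   -2\limsup\frac{{\cal J}(\HH\setminus D)}{\eps}.
\end{eqnarray*}
\end{lemma}
\prf We write $h_\pm(u)=h_\pm(u,v_0)$ and $\varpi=\frac12(h_+-h_-)$. By (\ref{hprime}) the functions $h_\pm$ are increasing
and convex on $]-\infty,0]$, they satisfy $|h_\pm|\le 1$, and
\begin{equation}\label{calib}
   h_+'h_-'=(h_++h_-)^2.
\end{equation}
Fix $\eta'>0$, and a cut-off function $\zeta\in C_0^\infty(D')$ with $0\le\zeta\le1$ and $\zeta=1$ on $D$. Define $u\le 0$ and $\omega$ by
\[ \tfrac12\,(h_++h_-)(u)=e^{2\min\{U+\eta',0\}},\qquad\omega=\zeta\,e^{-2\eta'}\,\frac{\varpi(u)}{\rho}. \]
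Both functions vanish outside of $\{U<-\eta'\}$. On this set (\ref{calib}) yields
\[ |\nabla U|^2-\tfrac14\,e^{-4(U+\eta')}|\nabla\varpi(u)|^2=|\nabla u|^2, \]
and also $|u|\le|U|$. By Lemma \ref{Lrlem} the measure of $D'\cap\{U<-\eta'\}$ is smaller than any power of $\eps$. Therefore,
again by this lemma, all terms in which a derivative falls on $\zeta$ or $\rho$ are $o(\eps)$. With $\tilde u=\zeta\sqrt\rho\,u$ we obtain
\[ \int_\HH\rho\,\Big(|\nabla U|^2-\frac14\,\rho^2e^{-4U}|\nabla\omega|^2\Big)\,dx\ge\int_{D'}|\nabla\tilde u|^2dx-o(\eps). \]
For $x\in D$ and $\pm L>0$ we have
\[ e^U|p|+\omega L\ge|L|\,\Big(\frac{e^{2U}}{\rho}\pm\omega\Big)\ge e^{-2\eta'}\,\frac{|L|}{\rho}\,h_\pm(u), \]
and $e^U|p|+\omega L\ge-2|L|$ everywhere. Furthermore, $h_\pm(u)\ge h_\pm^0+h_\pm^1(u-u_0)$ by convexity. Let
$\tilde N=\rho^{-3/2}(h_+^1N_++h_-^1N_-)$. Then Lemma \ref{duallem} implies that
\begin{eqnarray*}
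   M & \ge & \sum_\pm(h_\pm^0-u_0h_\pm^1)\int\frac{N_\pm}{\rho}\,dx
   +\int_{D'}\Big(\frac14\,|\nabla\tilde u|^2+\tilde u\tilde N\Big)\,dx\\
   & & -\,2{\cal J}(\HH\setminus D)-C\eta'\eps-o(\eps).
\end{eqnarray*}
The function $\tilde u$ vanishes on $\partial D'$, and $D'$ has diameter one. Hence the second integral is at least
\[ -\frac{1}{2\pi}\int\int\log\frac{1}{|x-x'|}\,\tilde N(x)\tilde N(x')\,dx\,dx'. \]
We split this double integral into three parts. By H\"older's inequality and Lemma \ref{Lrlem} with a large $r$, the region
$|x-x'|\le b^{1+\eta'}$ contributes $o(\eps)$. For fixed $r_0>0$ the region $|x-x'|>r_0$ contributes $O(\eps^2)$. In the remaining
region the logarithm is at most $(1+\eta')/\eps$. We divide by $\eps$ and let $\eps\to 0$, then $r_0\to 0$, and then $\eta'\to 0$.
Since $(\sigma\otimes\sigma)(\{x=x'\})=\sum_x\sigma(\{x\})^2$, this gives the claim. \prfe

We now evaluate this bound for a single ring of radius $R$. Let
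\[ {\cal H}(u,v_0)=A_+h_+(u,v_0)+A_-h_-(u,v_0),\qquad{\cal E}(R,u,v_0)=\frac{\pi Ru^2}{2}+\frac{{\cal H}(u,v_0)}{R}. \]

\begin{lemma}\label{radlem}
For $R$ near one there are smooth functions $u_0(R)<0$ and $v_0(R)$ such that, at $(u_0(R),v_0(R))$,
\begin{equation}\label{mR}
   \frac{{\cal H}-u_0{\cal H}_u}{R}-\frac{{\cal H}_u^2}{2\pi R^3}={\cal E}=:{\cal M}(R).
\end{equation}
We have ${\cal M}(1)=\pi\gamma^2$, ${\cal M}'(1)=0$ and
\[ {\cal M}''(1)=\pi\gamma^2\,\frac{2\gamma^2-3}{2\gamma^2+1}, \]
which is positive if and only if $j^2>1/12$.
\end{lemma}
\prf For $t$ near $\gamma$ we put
\[ u_0=-t,\quad v_0=\vartheta e^{2t},\quad\Gamma=\frac{1+v_0^2}{1-v_0^2},\quad
   R^2=\frac{4A_0e^{-2t}(1-v_0^2)}{\pi t}. \]
At $t=\gamma$ we have $v_0=v$, $\Gamma=\gamma$ and $R=1$, as well as
\[ \frac{d\Gamma}{dt}=2(\gamma^2-1),\qquad\frac{dR}{dt}=-\gamma-\frac{1}{2\gamma}. \]
Thus $R$ can be used as the parameter. Note that $\partial_{v_0}h_\pm=\pm(1-e^{4u})(1\pm v_0e^{2u})^{-2}$ and that
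$v_0e^{2u_0}=\vartheta$. From this and (\ref{hprime}) we find
\[ {\cal H}_{v_0}=0,\qquad{\cal H}_u=\pi R^2t,\qquad{\cal H}=\tfrac12\,\pi R^2t\,\Gamma. \]
Hence (\ref{mR}) holds with ${\cal M}=\frac\pi2Rt(t+\Gamma)$, and ${\cal E}$ is stationary in $(u,v_0)$. It follows that
${\cal M}'(R)=\partial_R{\cal E}=\frac\pi2\,t(t-\Gamma)$. One more differentiation gives ${\cal M}''(1)$, and we recall that
$\gamma^2=1/(1-4j^2)$. \prfe

\noindent
{\bf Proof of Theorem \ref{wellthm}\,:} Let $\eps\beta_\eps$ denote the bracket in the second line of (\ref{well}). If $c_1\le 1$ and
$C_1$ is large, then (\ref{well}) holds whenever $\beta_\eps\ge 1$, because $M\ge 0$. Suppose that the theorem fails for certain
data along a sequence $\eps\to 0$. Then we may assume that $\beta_\eps\to\beta\le1$, and (\ref{sequ}) is satisfied. Moreover,
$|\mu_\pm(D)-A_\pm|\le\beta$.

Let $\mu=\mu_++\mu_-$. Choose $x_1=(R,z_1)\in D$ such that $\mu(\{x_1\})$ is maximal, and put $\theta=\mu(D\setminus\{x_1\})$.
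We apply Lemma \ref{liminf} with $u_0(R)$ and $v_0(R)$ from Lemma \ref{radlem}. The constants $c_2,C>0$ below are independent of
$r_*$, once $r_*$ is small. Replacing $\rho$ by $R$ in Lemma \ref{liminf} affects only the part of $\mu$ away from $x_1$, and
so it causes an error of at most $Cr_*\theta$. By the choice of $x_1$ we have $\mu(D\setminus\{x\})\ge\theta$ for every $x$.
Since $h_\pm^1$ are bounded from below, we deduce that
\[ \sigma(D)^2-\sum_x\sigma(\{x\})^2=\int_D\sigma(D\setminus\{x\})\,d\sigma(x)\ge c_2\theta-C\beta. \]
In addition, $\sigma(D)={\cal H}_u+O(\beta)$. Using (\ref{mR}) and decreasing $c_2$, we arrive at
\[ \liminf\frac M\eps\ge{\cal M}(R)+(c_2-Cr_*)\,\theta-C\beta. \]
We fix $r_*$ so small that $Cr_*\le c_2/2$, and that ${\cal M}(R)\ge\pi\gamma^2+\frac14{\cal M}''(1)(R-1)^2$ for $|R-1|\le r_*$.
Now $M^\eps/\eps\to\pi\gamma^2$ and $\limsup{\cal J}(\{|x-x_1|>\eta\})/\eps\le\theta+\beta$. Hence (\ref{well}) holds with this
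point $x_1$ for small $\eps$, provided that $c_1$ is small and $C_1$ is large in terms of $v$. This is a contradiction. \prfe

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\section{Some technical results}
\label{tech_sect}

\subsection{Potentials of thin rings}

\begin{lemma}\label{green}
Let $n\in\{2,\ldots,5\}$, $K\ge 1$ and $K\eps\le 1$. Suppose that
\[ |S|\le K_0\,\eps b^{-2}\,{\bf 1}_{\{d\le 2b\}}+K\eps^2W_n,\qquad\int_{d\le1/2}|S|\,dx\le K_0\eps. \]
Let $u={\cal G}_nS$ and $I(r)=\frac{1}{2\pi}\int_{d<r}S\,dx$. Then, with $C$ depending only on $K_0$,
\begin{equation}\label{g1}
   |\nabla u|\le C\eps\,(b+d)^{-1}(1+d)^{2-n}\quad\mbox{in}\;\;\HH,
\end{equation}
\begin{equation}\label{g2}
   |\nabla u-I(d)\nabla\log d|\le\frac{C\eps}{d}\Big(K\eps+\frac bd+\sqrt d\Big)\quad\mbox{for}\;\;2b\le d\le\frac12,
\end{equation}
\begin{equation}\label{g3}
   \big\|u(x_0+b\,\cdot)-{\cal N}[b^2S(x_0+b\,\cdot)]\big\|_{C^1(Q)}\le CK\eps^2.
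\end{equation}
\end{lemma}
\prf Write $d'=|x'-x_0|$. As a function on $\R^n$, the part of $S$ in $\{d'\ge1/4\}$ is bounded by $CK\eps^2(1+|x'|)^{-n-1}$.
Hence its field is at most $CK\eps^2(1+|x|)^{1-n}$. For $d\ge1/2$ the field of the other part is at most $C\eps(1+|x|)^{1-n}$,
so that (\ref{g1}) holds in this region.

Let $d\le1/2$. It remains to consider the part of $S$ in $\{d'<1/4\}$. Its field is $\int k_n(x,x')S(x')\,dx'$, where $k_n$ is the
integral of the Newtonian field kernel of $\R^n$ over the $(n-2)$-sphere through $x'$. Integration over the tangent plane instead
of the sphere gives the planar kernel $k_0=(x-x')/(2\pi|x-x'|^2)$. At distance $t\le 1$ from the point of contact the two
integrands differ by $O(t^2(t+|x-x'|)^{-n})$. Hence
\[ |k_n-k_0|\le C\,(1+|\log|x-x'||)\le C\,|x-x'|^{-1/2}; \]
for $n=2$ the difference is just the bounded field of the mirror point. We have $|S(x')|\le C\eps(b+d)^{-2}$ for
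$|x-x'|\le(b+d)/2$. Splitting the integral at this distance, we find that
\[ \int_{d'<1/4}|k_n-k_0|\,|S|\,dx'\le C\eps\,(b+d)^{-1/2}. \]
For $d\le 2b$ the region $d'>2b$ contributes at most $CK\eps^2/b$ to $\int k_0S\,dx'$. This proves (\ref{g3}). For $d\ge 2b$ the difference
$k_0-\frac{1}{2\pi}{\bf 1}_{\{d'<d\}}\nabla\log d$ is bounded by $Cd'/d^2$ if $d'<d/2$, by $C/|x-x'|$ if $d/2\le d'\le 2d$, and by
$C/d'$ if $d'>2d$. Its integrals against the two terms in the bound for $S$ are therefore $O(\eps b/d^2)$ and $O(K\eps^2/d)$,
respectively. This proves (\ref{g2}). Finally, (\ref{g2}) and (\ref{g3}) imply (\ref{g1}) for $d\le1/2$. \prfe

\subsection{Non-degeneracy of the core}

\begin{lemma}\label{nondeg}
The operator ${\cal A}=D{\cal T}(\Theta_0)$ is invertible.
\end{lemma}
\prf By the Fredholm alternative it suffices to show injectivity. Let $(\phi_+,\phi_-,\tau)$ be in the kernel, and put
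$V=G_0(\psi_0)\ge 0$. The relation $\phi_\pm=-{\cal N}[V\phi_\mp+\tau y_1G_1(\psi_0)]$ extends $\phi_\pm$ to $\R^2$, where
\[ \Delta\phi_\pm=-V\phi_\mp-\tau y_1G_1(\psi_0),\qquad\phi_\pm(0)=0. \]
We expand $\phi_\pm$ in the functions $\cos\ell\theta$ of the polar angle, and we write $r=|y|$. The radial parts solve a homogeneous
initial value problem with zero data, so they vanish. For $\ell\ge 1$ the coefficients are multiples of $r^{-\ell}$ for $r\ge 1$.
The difference $\phi_+-\phi_-$ solves $\Delta\phi=V\phi$ and decays, whence $\phi_+=\phi_-=:\phi$ by the maximum principle.

The function $\partial_1\psi_0$ is annihilated by $\Delta+V$. Testing the equation for $\phi$ with it, we get
\[ 0=-\tau\int y_1\,\partial_1\big(G_2(\psi_0)\big)\,dy=\tau\int G_2(\psi_0)\,dy, \]
so that $\tau=0$. Next, $h=-\psi_0'(r)$ is a positive solution of the equation for $\ell=1$. We write the $\ell$-th coefficient of
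$\phi$ as $h\lambda_\ell$, and we multiply its equation by $rh\lambda_\ell$. This gives
\[ \int_0^\infty h^2\Big((\lambda_\ell')^2+\frac{\ell^2-1}{r^2}\,\lambda_\ell^2\Big)\,r\,dr=0. \]
Hence $\phi$ is a multiple of $\partial_1\psi_0$. Since $\int_Qy_1\phi\,dy=0$ and $\int_Qy_1\partial_1\psi_0\,dy<0$, it follows that
$\phi=0$. \prfe

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

\end{document}
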